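# Shortest Disjoint Paths in Planar Graphs and Fused Link Patterns

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed $k$, the shortest (min-sum) $k$ vertex-disjoint paths problem in undirected planar graphs can be solved in deterministic polynomial time. The terminals may lie anywhere, and the edge lengths are arbitrary non-negative integers. The same holds on every fixed surface. For positive, polynomially bounded lengths, we also count the optimal solutions.

The main step is an inverse Fomin type formula for terminals that do not share a face, which we obtain by fusing the endpoints of link patterns. A convexity and rounding argument then handles lengths given in binary.

## 1. Introduction

Whether $k$ given pairs of vertices can be joined by vertex-disjoint paths is a basic question of algorithmic graph theory. For fixed $k$, it is decidable in polynomial time in undirected graphs [RS95] and in directed planar graphs [Sch94]. Much less is known about finding such paths with minimum total length. Even in undirected planar graphs, the complexity of this problem for fixed $k$ is a long-standing open question; see [KS10, CS11, DIKM18, MMPS24].

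In this article we show that the planar problem is solvable in polynomial time. The idea comes from the work of Karrila, Lafay, Peltola and Roussillon [KLPR24] on fused branches of the uniform spanning tree. We first review the two backgrounds and then state the results.

### 1.1. Algorithmic framework

For $k=2$ and small integer lengths, Björklund and Husfeldt [BH19] gave a randomized polynomial algorithm in general graphs. They also counted the optimal solutions in cubic planar graphs [BH18].

The other planar results restrict the position of the terminals:

- Colin de Verdière and Schrijver [CS11] treat sources on one face and sinks on another.
- Kobayashi and Sommer [KS10] treat two pairs on two faces, and three pairs on one face.
- Borradaile, Nayyeri and Zafarani [BNZ15] treat pairs that appear consecutively around one face.
- Datta, Iyer, Kulkarni and Mukherjee [DIKM18] use determinants to treat any fixed number of pairs on one face, for small lengths and including counting. This is the algorithmic work closest to ours.
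- Kobayashi and Terao [KT22] allow one terminal to lie off that face.

Arbitrary terminals were handled on the square grid in [MMPS24]. The problem in which each path must itself be a shortest path is a special case, solved in [Loc21] (see [PSW25] for planar graphs). To our knowledge, the general planar problem was open already for $k=3$ and unit lengths. The most recent work on these problems known to us dates from 2025.

### 1.2. Fomin type formulas and fusion

Fomin's determinant [Fom01] is a signed sum over systems of disjoint paths, in which different pairings of the endpoints are mixed. If all endpoints lie on one face, the possible pairings are planar link patterns, and linear combinations of determinants separate them [KW11, KKP20].

In [KLPR24], groups of consecutive endpoints are *fused* into single points. The patterns with no link inside a group are called *valenced link patterns*. The fact we borrow is that they remain linearly independent after fusion, however large the groups are (properties (FUS) and (LIN) there).

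For terminals in general position, we cut the surface open into a disc. A system of paths becomes a link pattern with many additional endpoints on the cuts. We attach a matrix in $\mathrm{SL}_2$ to each cut. When this matrix tends to infinity, all endpoints on each side of the cut fuse. The linear independence of valenced link patterns then separates all isotopy classes of path systems, and there are only polynomially many of them.

Several ingredients are classical. Kenyon [Ken11, Ken14] and Kenyon and Wilson [KW15] used $\mathrm{SL}_2$ connections to record the topology of loops and forests. The independence of the trace functions of multicurves is known in character variety theory [FG06], and that of non-crossing bracket monomials goes back to [RTW32]. We prove the versions that we need.

### 1.3. Main results: shortest linkages

Throughout, $G=(V,E)$ is a connected simple undirected graph with $n$ vertices. It is given with a cellular embedding in a closed surface of Euler genus $g$, orientable or not. Planar graphs have $g=0$.

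Let $t_1,\dots,t_{2k}$ be distinct vertices, called *terminals*, and let $\alpha$ be a partition of $\{1,\dots,2k\}$ into pairs. An *$\alpha$-linkage* consists of $k$ vertex-disjoint paths that join the terminals according to $\alpha$. Each edge has a length $\ell(e)\in\{0,1,\dots,W\}$, where $W\ge2$. The length of a linkage is the sum of the lengths of its edges.

**Theorem 1.1.** *A deterministic algorithm finds a shortest $\alpha$-linkage, or reports that none exists, in time $n^{O(k+g)}(\log W)^{O(1)}$.*

Assign to each terminal a face incident to it. Call the chosen faces *marked*, and let $b\le 2k$ be their number.

**Theorem 1.2.** *If all lengths are positive, then the number of shortest $\alpha$-linkages, and one of them if any exists, can be computed deterministically in time $2^{O(k)}n^{O(g+b)}W^{O(1)}$.*

For unit lengths, Theorem 1.2 already settles the problem. It also gives fixed-parameter tractability in $k$ when $g$ and $b$ are bounded. We make no claim about directed graphs, or about fixed-parameter tractability when $b$ is unbounded.

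### 1.4. Algebraic results: pure partition functions

Let $(x_e)_{e\in E}$ and $(d_u)_{u\in V}$ be indeterminates. Let $\Delta$ be the symmetric matrix with diagonal entries $d_u$, entries $-x_e$ at the edges, and zeros elsewhere. Define the *pure partition function*

$$
Z_\alpha:=\sum_{P\ \text{an }\alpha\text{-linkage}}\ \Big(\prod_{e\in P}x_e\Big)\det\Delta_{V\setminus V(P)},
\tag{1.1}
$$

where the subscript denotes a principal submatrix.

**Theorem 1.3.** *We have*

$$
Z_\alpha=\sum_{\xi\in\Xi}c_\xi\operatorname{Pf}A_\xi,\qquad |\Xi|=4^k(2n+1)^{3(g+b-1)},
$$

*where $c_\xi\in\mathbb Q$, and each $A_\xi$ is a skew-symmetric matrix of size $2n+2k$ whose entries are affine functions of $x,d$ with integer coefficients. All $c_\xi$ and $A_\xi$ can be computed in time $2^{O(k)}n^{O(g+b)}$.*

Sections 2 and 3 prove Theorems 1.2 and 1.3. Section 4 proves Theorem 1.1, using an optimization lemma from Appendix A. Appendix B gives two applications.

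## 2. Multicurves and a Fomin type Pfaffian

In this section we construct a Pfaffian whose expansion records the topology of path systems.

### 2.1. Cutting the surface

Remove an open disc from each marked face, and call the resulting surface $\Sigma$. Join each terminal $t_a$, inside its marked face, to a new vertex $\hat t_a\in\partial\Sigma$ by a *pendant edge* of length zero. We extend all linkages by the pendant edges. The sets $V$ and $E$ keep their original meaning. Put $m:=g+b-1$.

The next lemma is the standard tree–cotree construction [Epp03].

**Lemma 2.1.** *In polynomial time, one can find $m$ disjoint simple arcs with ends on $\partial\Sigma$ that cut $\Sigma$ into a disc. They avoid all vertices and pendant edges, and each arc crosses each edge at most twice.*

*Proof.* Take a spanning forest of the dual graph with one tree rooted at each marked face. The edges of $G$ that it does not cross form a connected spanning subgraph $G'$, whose $b$ faces are discs with one hole each. By Euler's formula, $G'$ consists of a spanning tree and $m$ further edges.

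For each further edge, extend its dual edge at both ends along the forest to the holes. The extensions run in trees, so they can be drawn disjointly. The surface $\Sigma$ is a thickening of $G'$, and each arc cuts across the band of one further edge. What remains is a thickened tree. ∎

Call these arcs *cuts*, and call the disc $\Omega$. The $j$-th cut gives two intervals $I_j^+,I_j^-\subset\partial\Omega$, called *sides*. The $2m$ sides and the $2k$ points $\hat t_a$ are called *sites*. We order the sites linearly along $\partial\Omega$.

### 2.2. Diagrams and trace functions

A *multicurve* is a disjoint union of simple closed curves in the interior of $\Sigma$ and $k$ simple arcs that pair up the points $\hat t_a$. We take all curves transverse to the cuts. Isotopies fix $\partial\Sigma$.

Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\langle v,v'\rangle=v^{\mathsf T}Jv'$. Take $M_1,\dots,M_m\in\mathrm{SL}_2(\mathbb R)$ and $v_1,\dots,v_{2k}\in\mathbb R^2$. For an oriented curve $\gamma$, let $M(\gamma)$ be the ordered product with a factor $M_j^{\pm1}$ each time $\gamma$ leaves $\Omega$ through $I_j^\pm$. The *trace function* of a multicurve $C$ is

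$$
T_C(M,v):=\prod_{\substack{\text{arcs }\gamma\text{ from }\hat t_a\text{ to }\hat t_{a'}\\ a<a'}}\langle v_a,M(\gamma)v_{a'}\rangle\ \prod_{\text{closed curves }\gamma}\operatorname{tr}M(\gamma).
$$

The orientation of a closed curve is irrelevant, since $\operatorname{tr}M=\operatorname{tr}M^{-1}$ in $\mathrm{SL}_2$.

Inside $\Omega$, a multicurve consists of disjoint chords and circles. It is *reduced* if there are no circles and no chord has both ends on the same side. The chords then form a valenced link pattern, in which $I_j^+$ and $I_j^-$ have the same number $s_j$ of endpoints. We call such a pattern a *diagram*. A diagram $D$ determines its multicurve up to isotopy, and it determines the trace function $T_D$.

**Lemma 2.2.** *Every multicurve $C$ can be turned into a diagram $D$ by isotopies and the deletion of some number $o$ of contractible closed curves, without increasing the number of crossings with any cut. Moreover, $T_C=2^oT_D$.*

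*Proof.* Delete the circles in $\Omega$, each of which has trace $2$. If some chord has both ends on one side, push an innermost such chord across the cut. This removes two crossings and cancels two adjacent factors $M_j$ and $M_j^{-1}$. Repeat until the multicurve is reduced. ∎

### 2.3. The Pfaffian expansion

Consider the exterior algebra with generators $\eta_1,\dots,\eta_{2k}$ and $\psi_u^1,\psi_u^2$ for $u\in V$. Write $\psi_u=(\psi_u^1,\psi_u^2)^{\mathsf T}$ and $\nu_u=\psi_u^1\psi_u^2$. For an edge $e=uu'$ and a terminal $t_a$, set

$$
B_e=B_{uu'}:=\psi_u^{\mathsf T}J^{-1}M(uu')\psi_{u'},\qquad
B_a:=\eta_a\,v_a^{\mathsf T}J\psi_{t_a}=\psi_{t_a}^{\mathsf T}Jv_a\,\eta_a .
$$

We have $B_{uu'}=B_{u'u}$, because $M^{\mathsf T}J=JM^{-1}$ in $\mathrm{SL}_2$. Let $A(M,v)$ be the skew-symmetric matrix of the two-form

$$
\omega=\sum_{u}d_u\nu_u+\sum_{e}x_eB_e+\sum_aB_a .
$$

Thus $\operatorname{Pf}A(M,v)$ is the coefficient of $\eta_1\cdots\eta_{2k}\prod_u\nu_u$ in $e^\omega$.

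A *configuration* $C$ is a vertex-disjoint union of a linkage with any pairing $\alpha_C$, some cycles, and some doubled edges. Its paths and cycles form a multicurve, whose trace function we denote by $T_C$. Its weight is

$$
w(C):=(-1)^{\#\text{cycles}+\#\text{doubled edges}}\prod_{u\notin C}d_u\prod_{e\in C}x_e,
$$

where a doubled edge contributes $x_e^2$. Define the sign $\varepsilon(\alpha)$ by $\prod_{\{a<a'\}\in\alpha}(-\eta_a\eta_{a'})=\varepsilon(\alpha)\,\eta_1\cdots\eta_{2k}$.

**Proposition 2.3.** *We have $\operatorname{Pf}A(M,v)=\sum_C\varepsilon(\alpha_C)\,w(C)\,T_C(M,v)$, where the sum is over all configurations.*

*Proof.* Two-forms commute, so

$$
e^\omega=\prod_u(1+d_u\nu_u)\prod_e\big(1+x_eB_e+\tfrac12x_e^2B_e^2\big)\prod_a(1+B_a).
$$

A term of top degree uses every pendant edge once. At each $u\in V$, it uses either $\nu_u$ or exactly two edge ends. These terms therefore correspond to configurations.

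From $\psi_u\psi_u^{\mathsf T}=\nu_uJ$ we get $\psi_uB_{uu'}=\nu_uM(uu')\psi_{u'}$. Apply this repeatedly along each component. Since $J^2=-1$, a path $\gamma$ from $\hat t_a$ to $\hat t_{a'}$ contributes

$$
-\eta_a\eta_{a'}\langle v_a,M(\gamma)v_{a'}\rangle\prod_{u\in\gamma}\nu_u .
$$

Since $\psi_u^{\mathsf T}J^{-1}M\psi_u=-(\operatorname{tr}M)\nu_u$, a cycle $\gamma$ contributes $-\operatorname{tr}M(\gamma)\prod_{u\in\gamma}\nu_u$. The same identity gives $\frac12B_{uu'}^2=-\nu_u\nu_{u'}$. Multiplying the contributions proves the formula. ∎

**Example 2.4.** Let $k=2$. If all $M_j$ are the identity, the three pairings cannot be separated, because

$$
\langle v_1,v_2\rangle\langle v_3,v_4\rangle-\langle v_1,v_3\rangle\langle v_2,v_4\rangle+\langle v_1,v_4\rangle\langle v_2,v_3\rangle=0 .
$$

Now let $t_1,t_2,t_3$ lie on one face of a planar graph and $t_4$ on another, and let the cut start between $\hat t_3$ and $\hat t_1$. The linkages of the three pairings then have trace functions

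$$
\langle v_1,v_2\rangle\langle v_3,M_1^jv_4\rangle,\qquad
\langle v_1,M_1v_3\rangle\langle v_2,M_1^jv_4\rangle,\qquad
\langle v_2,v_3\rangle\langle v_1,M_1^jv_4\rangle\qquad(j\in\mathbb Z),
$$

for a suitable naming of the sides. By the next section, all these functions are linearly independent.

## 3. Fusion and inversion

We now invert the expansion of Proposition 2.3.

### 3.1. Properties of the trace functions

**Proposition 3.1.** *The trace functions of diagrams have the following properties.*

**(FUS) Fusion.** *Attach a nonzero vector $p_I\in\mathbb R^2$ to each site $I$, with $p_{\hat t_a}=v_a$. There are matrices $M_j(t)\in\mathrm{SL}_2(\mathbb R)$ such that for every diagram $D$,*

$$
\lim_{t\to\infty}t^{-(s_1+\dots+s_m)}\,T_D(M(t),v)=\pm\prod_{\text{chords }\{I<I'\}\text{ of }D}\langle p_I,p_{I'}\rangle ,
\tag{3.1}
$$

*with a sign that depends only on $D$.*

**(LIN) Linear independence.** *The functions $T_D$ are linearly independent.*

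*Proof of* (FUS). The matrix $R_j:=p_{I_j^+}\,p_{I_j^-}^{\mathsf T}J$ has rank one. Hence $R_j=U\operatorname{diag}(1,0)U'$ for some $U,U'\in\mathrm{SL}_2(\mathbb R)$. Put $M_j(t)=U\operatorname{diag}(t,1/t)U'$. Using $M^{-1}=J^{-1}M^{\mathsf T}J$, we find

$$
t^{-1}M_j(t)\to p_{I_j^+}\langle p_{I_j^-},\cdot\,\rangle,\qquad
t^{-1}M_j(t)^{-1}\to-p_{I_j^-}\langle p_{I_j^+},\cdot\,\rangle .
$$

After this substitution, the factor of each arc or closed curve splits into one bracket for each of its chords.

*Proof of* (LIN). We first show that the products in (3.1) are linearly independent polynomials. Write $p_I=(y_I,z_I)$. Order the monomials lexicographically, with the variables $y_I$ first and in the order of the sites. For $I<I'$, the leading monomial of $\langle p_I,p_{I'}\rangle$ is $y_Iz_{I'}$. So the leading monomial of the product is

$$
\prod_Iy_I^{\mathrm{op}(I)}z_I^{\mathrm{cl}(I)},
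$$

where $\mathrm{op}(I)$ and $\mathrm{cl}(I)$ count the chords that open and close at $I$.

Within a site, all closing ends precede all opening ends. Otherwise an opening end would be followed immediately by a closing end, and the two would form a chord inside the site. Hence the numbers $\mathrm{op}(I)$ and $\mathrm{cl}(I)$ determine the parenthesis word of $D$, and thus $D$. Distinct diagrams therefore have distinct leading monomials.

Now suppose that $\sum_Dc_DT_D=0$ is a nontrivial finite relation. Let $s$ be the largest value of $s_1+\dots+s_m$ among diagrams with $c_D\ne0$. Substitute $M(t)$, divide by $t^s$ and let $t\to\infty$. By (FUS), we obtain a nontrivial relation between the products in (3.1), a contradiction. ∎

In particular, the diagram in Lemma 2.2 is determined by $C$. We denote it by $D(C)$.

### 3.2. Proof of Theorem 1.3

The paths and cycles of a configuration use at most $n$ edges of $E$. By Lemma 2.1, $D(C)$ therefore belongs to the set $\mathcal D$ of diagrams with all $s_j\le2n$.

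By the proof of (LIN), such a diagram is specified by the numbers $s_j,\mathrm{op}(I_j^+),\mathrm{op}(I_j^-)$ and one bit for each terminal. Hence $|\mathcal D|\le4^k(2n+1)^{3m}$, and we can list $\mathcal D$ by testing all these choices.

Let $\Xi$ be the set of points $(M,v)$ in which each $v_a$ is a standard basis vector and

$$
M_j=\begin{pmatrix}1&a_j\\0&1\end{pmatrix}\begin{pmatrix}1&0\\a_j'&1\end{pmatrix}\begin{pmatrix}1&a_j''\\0&1\end{pmatrix},\qquad a_j,a_j',a_j''\in\{0,\dots,2n\}.
\tag{3.2}
$$

We index these points by their parameters, so that $|\Xi|=4^k(2n+1)^{3m}$. For $\xi=(M,v)$, write $A_\xi=A(M,v)$.

**Lemma 3.2.** *Let $q:\mathcal D\to\mathbb Z$ have values of polynomial bit length. In time $2^{O(k)}n^{O(g+b)}$, one can compute rationals $c_\xi$ with $\sum_{\xi\in\Xi}c_\xi T_D(\xi)=q(D)$ for all $D\in\mathcal D$.*

*Proof.* Each $T_D$ is linear in each $v_a$ and has degree at most $2n$ in each parameter of (3.2). A linear combination that vanishes on $\Xi$ thus vanishes for all real values of the parameters.

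The matrices (3.2) with real parameters include all elements of $\mathrm{SL}_2(\mathbb R)$ with nonzero lower left entry, and these are dense. By (LIN), the combination is trivial.

So the rows of the matrix $(T_D(\xi))_{D,\xi}$ are independent, and the linear system is solvable. Its entries are integers of polynomial bit length, and Gaussian elimination gives the time bound. ∎

*Proof of Theorem 1.3.* Apply Lemma 3.2 with $q(D)=\varepsilon(\alpha)\,2^{\#\text{closed curves of }D}$ if $D$ has pairing $\alpha$, and $q(D)=0$ otherwise. Proposition 2.3 and Lemma 2.2 give

$$
\sum_\xi c_\xi\operatorname{Pf}A_\xi=\sum_{C:\ \alpha_C=\alpha}2^{\#\text{cycles of }C}\,w(C).
$$

Fix the linkage $P$ of $C$ and sum over the cycles and doubled edges. This sum is the expansion of $\det\Delta_{V\setminus V(P)}$ over permutations: doubled edges are transpositions, and each cycle has two orientations. We obtain (1.1). ∎

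### 3.3. Proof of Theorem 1.2

Substitute $d_u=1$ and $x_e=z^{\ell(e)}$. Since the lengths are positive, every determinant in (1.1) has constant term $1$. Hence $Z_\alpha=0$ if there is no $\alpha$-linkage. Otherwise, its lowest term is $Nz^L$, where $L$ is the minimum length and $N$ is the number of shortest $\alpha$-linkages.

Each Pfaffian in Theorem 1.3 becomes an integer polynomial in $z$ of degree at most $nW$. It can be computed in time $(nW)^{O(1)}$ by evaluation and interpolation. This gives $L$ and $N$.

To find a solution, go through the edges one by one, and set $x_e=0$ permanently whenever this leaves $L$ unchanged. A shortest linkage survives, and it contains every remaining edge. So the remaining edges form a shortest linkage. ∎

The same argument works within one isotopy class, which is the form needed in Section 4.

**Proposition 3.3.** *In time $2^{O(k)}n^{O(g+b)}$, one can compute a list of $\alpha$-linkages such that every $\alpha$-linkage is isotopic to a member of the list.*

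*Proof.* Fix $D\in\mathcal D$ with pairing $\alpha$ and no closed curves. Apply Lemma 3.2 to $\varepsilon(\alpha)$ times the indicator function of $D$. This computes

$$
\sum_{C:\ D(C)=D}2^{\#\text{cycles of }C}\,w(C).
$$

All cycles of such a $C$ are contractible, so its linkage $P$ satisfies $T_P=T_D$, and hence $D(P)=D$. With $d_u=1$ and $x_e=z$, the lowest term therefore counts the linkages with diagram $D$ that have the fewest edges. If there is one, we find it by deleting edges as above. We do this for every $D$. ∎

## 4. Lengths in binary

Theorem 1.1 follows by applying the next result to each linkage listed in Proposition 3.3 and keeping the shortest output.

**Proposition 4.1.** *Given an $\alpha$-linkage $P_0$, one can compute in time $n^{O(k+g)}(\log W)^{O(1)}$ an $\alpha$-linkage that is no longer than any linkage isotopic to $P_0$.*

We encode linkages by face labels in a free group, as Schrijver does [Sch94]. We then relax the labels to points of a tree. Half-integrality and persistence of such relaxations go back to Nemhauser and Trotter [NT75] and, for trees, to Hirai [Hir15]. The topology of the relaxed optimum will allow us to round it exactly.

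A linkage has fewer than $n$ edges in $E$. After replacing $\ell$ by $n\ell+1$ on $E$, we may thus assume that these edges have positive lengths.

### 4.1. Labelings

Let $\mathcal T$ be the Cayley tree of the free group on $\mathsf a_1,\dots,\mathsf a_k$. It has an edge of *color* $i$ from $w$ to $w\mathsf a_i$ for each group element $w$. We regard the edges as unit segments and write $\operatorname{dist}$ for the metric. Vertices of $\mathcal T$ are called *integral* points. Vertices and midpoints of edges are called *half-integral* points.

From now on, *faces* are those of the graph with its pendant edges in $\Sigma$. They are discs. A face is *outer* if it meets $\partial\Sigma$. Lift the graph to the universal cover $\widetilde\Sigma$, and fix a base point on $\partial\widetilde\Sigma$ in an outer face.

Choose a transverse orientation of each path of $P_0$. Along a curve, read $\mathsf a_i^{\pm1}$ at each crossing of the $i$-th path, according to the direction. The resulting group element is invariant under homotopy with fixed ends. This defines a homomorphism $\phi$ from $\pi_1(\Sigma)$ to the free group. It also defines a label $\lambda_0(F)$ for each lifted face $F$, read along any curve from the base point to $F$.

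A *labeling* is a map $\lambda$ from the lifted faces to $\mathcal T$ such that:

1. $\lambda(\gamma F)=\phi(\gamma)\lambda(F)$ for all $\gamma\in\pi_1(\Sigma)$;
2. $\lambda=\lambda_0$ on outer faces;
3. $\operatorname{dist}(\lambda(F),\lambda(F'))\le1$ whenever $F$ and $F'$ share a vertex.

A labeling is stored through its values on one lift of each face. Its cost is

$$
\operatorname{cost}(\lambda):=\sum_{e\in E}\ell(e)\operatorname{dist}\big(\lambda(F_e),\lambda(F_e')\big),
$$

where $F_e,F_e'$ are the faces on the two sides of a lift of $e$.

**Lemma 4.2.** *Every linkage isotopic to $P_0$ gives an integral labeling whose cost equals its length. Conversely, from every integral labeling one can extract an $\alpha$-linkage whose length is at most the cost.*

*Proof.* For the first claim, read the crossings of the new linkage. Isotopic linkages give the same group element on every curve with ends on the boundary, so conditions 1 and 2 hold. Condition 3 holds because each vertex is visited at most once.

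For the converse, consider the edges whose two faces have different labels. Give each the color of the edge of $\mathcal T$ between these labels. Around a vertex of $G$, the labels take at most two values, and these are adjacent. So the colored edges at that vertex have a single color, and their number is even.

The color classes are therefore vertex-disjoint. The only vertices of odd degree in color $i$ are the two ends of the $i$-th path of $P_0$. Hence each color class contains the required path. ∎

### 4.2. Half-integrality

**Lemma 4.3.** *In polynomial time, one can compute a half-integral labeling of minimum cost among all labelings.*

*Proof.* Let $\lambda$ be a half-integral labeling. In Steps 1 and 2 we construct a half-integral labeling $\lambda^+$ that costs no more than any labeling within distance $\frac12$ of $\lambda$ at every face.

*Step 1: a linear program.* Removing the interior of an edge splits $\mathcal T$ into two *half-trees* $H$ and $\bar H$. For $x\in\mathcal T$, put $y_H(x)=\max(0,1-\operatorname{dist}(x,H))$. Then

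$$
y_H+y_{\bar H}=1,\qquad \operatorname{dist}(x,x')=\tfrac12\sum_H|y_H(x)-y_H(x')| .
$$

Also, $y_H(x)+y_{H'}(x')\le1$ whenever $\operatorname{dist}(x,x')\le1$ and $\operatorname{dist}(H,H')\ge2$.

Introduce equivariant unknowns $y_{H,F}\in[0,1]$ with $y_{H,F}+y_{\bar H,F}=1$. Prescribe $y_{H,F}=y_H(\lambda(F))\in\{0,1\}$ if $F$ is outer, or if the closed edge defining $H$ does not contain $\lambda(F)$. Impose

$$
y_{H,F}+y_{H',F'}\le1\qquad\text{if }\operatorname{dist}(H,H')\ge2\text{ and }F,F'\text{ are equal or share a vertex.}
\tag{4.1}
$$

Minimize $\frac12\sum_e\ell(e)\sum_H|y_{H,F_e}-y_{H,F_e'}|$.

There are $O(k)$ free unknowns per face of $\Sigma$. A constraint (4.1) holds automatically unless both defining edges lie within distance $3$ of $\lambda(F)$. So this is a linear program of polynomial size. Each labeling within distance $\frac12$ of $\lambda$ gives a feasible point whose value is its cost.

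For $\theta\in(0,\frac12)$, the map $y\mapsto\frac12(\mathbf 1_{y>\theta}+\mathbf 1_{y\ge1-\theta})$ is monotone and commutes with $y\mapsto1-y$. It therefore preserves feasibility. Its average over $\theta$ is $y$, so by monotonicity it preserves the objective on average. Trying all relevant thresholds gives an optimum with values in $\{0,\frac12,1\}$.

*Step 2: back to the tree.* Let $S_F$ be the intersection of the half-trees with $y_{H,F}=1$. By (4.1), these half-trees meet pairwise. The prescribed ones confine the intersection to a finite subtree. By the Helly property, $S_F$ is a nonempty finite subtree.

By (4.1) again, $y_{H,F}$ is monotone in $H$. It follows that $y_{H,F}$ equals $1$, $\frac12$ or $0$ according as $S_F$ lies inside $H$, partly inside $H$, or outside $H$.

Let $\lambda^+(F)$ be the center of $S_F$, which is half-integral, and let $r_F$ be its radius. In a tree,

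$$
\max_{s\in S_F}\operatorname{dist}(x,s)=\operatorname{dist}(x,\lambda^+(F))+r_F\qquad\text{for all }x.
$$

For faces $F,F'$ sharing a vertex, put $a=\max_{s\in S_F}\operatorname{dist}(s,S_{F'})$, and define $a'$ symmetrically. Write $\delta=\operatorname{dist}(\lambda^+(F),\lambda^+(F'))$. The last display gives $\delta+r_F\le r_{F'}+a$ and $\delta+r_{F'}\le r_F+a'$. Hence

$$
\delta\le\tfrac12(a+a').
$$

If $a\ge2$, there are half-trees at distance $2$ with $y_{H,F}\ge\frac12$ and $y_{H',F'}=1$, contrary to (4.1). So $a,a'\le1$, and $\lambda^+$ is a labeling.

If $a=1$, some half-tree meets $S_F$ and misses $S_{F'}$. Its edge contributes at least $\frac12$ to $\frac12\sum_H|y_{H,F}-y_{H,F'}|$. The same holds for $a'$, and if the two edges coincide, that edge contributes $1$. So this sum is at least $\delta$, and $\operatorname{cost}(\lambda^+)$ is at most the value of the linear program.

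*Step 3: iteration.* Every lifted face can be reached from an outer face by crossing at most $|E|$ edges. Hence any labeling $\mu$ is within distance $2|E|$ of $\lambda$ at every face.

Move each $\lambda(F)$ a fraction $1/(4|E|)$ of the way to $\mu(F)$. In a tree, the distance between two points moving along geodesics at constant speeds is convex in time. So the result is a labeling, and

$$
\operatorname{cost}(\lambda^+)\le\operatorname{cost}(\lambda)-\frac{\operatorname{cost}(\lambda)-\operatorname{cost}(\mu)}{4|E|}.
$$

Start from $\lambda_0$ and iterate. After $O(|E|\log(nW))$ steps, the gap to the infimum of the cost is less than $\frac12$. The costs of half-integral labelings lie in $\frac12\mathbb Z$, so no further decrease is possible. By the displayed inequality, the gap is then zero. ∎

### 4.3. Persistence

Fix the optimal labeling $\lambda$ from Lemma 4.3. A *rounding* of $\lambda$ replaces each midpoint label, equivariantly, by an end of its edge.

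**Lemma 4.4.** *For each integral labeling $\mu$, some rounding $\mu'$ of $\lambda$ is a labeling with $\operatorname{cost}(\mu')\le\operatorname{cost}(\mu)$.*

*Proof.* Let $\mu'$ round each midpoint $\lambda(F)$ towards $\mu(F)$, and put $r_F=\operatorname{dist}(\mu'(F),\mu(F))$. For small $\epsilon>0$, let $\lambda_\epsilon$ move $\lambda(F)$ a distance $\epsilon r_F$ towards $\mu(F)$.

Fix faces $F,F'$ sharing a vertex. For a map $\rho$, write $\delta(\rho)=\operatorname{dist}(\rho(F),\rho(F'))$. We claim that $\delta(\mu')\le1$ and

$$
\delta(\lambda_\epsilon)-\delta(\lambda)\le\epsilon\big(\delta(\mu)-\delta(\mu')\big).
\tag{4.2}
$$

Suppose first that $\lambda(F)\ne\lambda(F')$. Say that $F$ *approaches* if the geodesic from $\lambda(F)$ to $\mu(F)$ starts in the direction of $\lambda(F')$, and likewise for $F'$.

- If neither face approaches, then $\delta(\mu)=r_F+\delta(\mu')+r_{F'}$. So (4.2) is an equality, and $\delta(\mu')\le1$.
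- If only $F'$ approaches, then $\mu'(F')$ lies between $\lambda(F)$ and $\lambda(F')$. Hence $\operatorname{dist}(\mu(F),\mu'(F'))=r_F+\delta(\mu')$. The left side of (4.2) is $\epsilon(r_F-r_{F'})$, and (4.2) follows from the triangle inequality. The case where only $F$ approaches is symmetric.
- If both approach, the left side is $-\epsilon(r_F+r_{F'})$, and the triangle inequality applies again.

In the last two cases, $\delta(\mu')$ is an integer at most $\frac32$, so it is at most $1$.

Suppose now that $\lambda(F)=\lambda(F')$. If both geodesics start in the same direction, then $\delta(\mu')=0$, and the left side of (4.2) is $\epsilon|r_F-r_{F'}|\le\epsilon\delta(\mu)$. Otherwise, the computation of the first case applies. This proves the claim, and $\mu'$ is a labeling.

Next we check that $\lambda_\epsilon$ is a labeling. Only pairs with $\delta(\lambda)=1$ matter. If $\delta(\mu')=1$, the right side of (4.2) is at most zero. If $\delta(\mu')=0$, both faces approach, and the distance does not increase.

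Summing (4.2) over the edges with weights $\ell(e)$, and using the optimality of $\lambda$, gives $0\le\epsilon(\operatorname{cost}(\mu)-\operatorname{cost}(\mu'))$. ∎

### 4.4. Topology of the rounding problem

Call a face *undecided* if its label is a midpoint, say between $w$ and $w\mathsf a_i$. Encode a rounding by setting $u_F=+1$ if it chooses $w\mathsf a_i$, and $u_F=-1$ otherwise. This gives one variable for each undecided face of $\Sigma$.

We extend $\lambda$ to the lifted vertices, including the lifts of the $\hat t_a$. The labels around a vertex $v$ form a set of diameter $0$, $\frac12$ or $1$. Let $\lambda(v)$ be the center of this set if the diameter is $0$ or $1$, and the midpoint that it contains if the diameter is $\frac12$. Then $\lambda(v)$ is half-integral, and it lies within distance $\frac12$ of every label around $v$.

Call $v$ a *contact* if at least two different midpoints occur around it. Then $\lambda(v)$ is integral. Each face at $v$ is labeled either by $\lambda(v)$, or by the midpoint between $\lambda(v)$ and some $\lambda(v)\mathsf a_i^{\sigma}$ with $\sigma=\pm1$. In the latter case we say that this corner has *type* $\mathsf a_i^\sigma$. Its face is rounded away from $\lambda(v)$ exactly when $\sigma u_F=1$.

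At any other vertex, the labels lie in one closed edge of $\mathcal T$, and rounding cannot violate condition 3. This gives two facts.

**(a)** A rounding is a labeling if and only if, at each contact, all corners with $\sigma u_F=1$ have the same type.

**(b)** An edge $e$ whose two faces carry the same midpoint costs $\frac12\ell(e)|u_F-u_{F'}|$. The cost of any other edge is an affine function of $u$.

We next triangulate $\Sigma$. Place a node in each face, on $\partial\Sigma$ if the face is outer, and join it to the vertex at each of its corners. This divides $\Sigma$ into quadrilaterals $vFv'F'$, one for each edge $vv'$. If the labels of $F$ and $F'$ are at distance at most $\frac12$, add the diagonal $FF'$. Otherwise $\lambda(v)=\lambda(v')$, and we add the diagonal $vv'$.

In the resulting triangulation $\mathcal K$, adjacent nodes have labels at distance at most $\frac12$. Let $\Lambda$ be the system of disjoint curves, transverse to $\mathcal K$, that separates the nodes with integral labels from those with midpoint labels. It consists of $2k$ arcs and some two-sided closed curves.

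Along a lift of one such curve, the labels on both sides are constant. So each curve of $\Lambda$ has a *type* $\mathsf a_i^\sigma$: the direction from its integral label to its midpoint label.

**Lemma 4.5.** *No closed curve of $\Lambda$ bounds a disc in $\Sigma$.*

*Proof.* Otherwise, take an innermost such disc and lift it. The nodes inside have a common label $p$, and their neighbors outside have a common label $q\ne p$. None of the inside nodes lies on the boundary.

Some face node lies inside. If not, an inside vertex would be surrounded by faces labeled $q$, and its own label would be $q$.

Relabel the inside nodes by $q$, equivariantly. Adjacent nodes of $\mathcal K$ remain within distance $\frac12$, so we obtain a labeling.

Consider an edge of $G$ between a face inside the disc and a face not inside it. Such an edge exists. If its diagonal is $FF'$, the distance across it drops from $\frac12$ to $0$. If its diagonal is $vv'$, then $\lambda(v)=q$, and the distance drops from $1$ to at most $\frac12$. The distances across edges not arising in this way are unchanged. The cost thus decreases strictly, which contradicts optimality. ∎

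A *tripod* is an embedded three-legged star that meets $\Lambda$ only at its three ends, with these ends on three different curves.

**Lemma 4.6.** *Every family of disjoint tripods has $O(k+g)$ members.*

*Proof.* Cut $\Sigma$ along the closed curves of $\Lambda$. By Lemma 4.5, no piece is a disc, unless it is all of $\Sigma$. The Euler characteristics of the pieces sum to $1-m$. A piece with $\chi<0$ has at most $2-\chi\le3|\chi|$ boundary circles, so these pieces have at most $3m$ boundary circles in total.

An annulus or Möbius band that contains a tripod must contain an arc of $\Lambda$, so it meets $\partial\Sigma$. There are at most $b$ such pieces, each with at most one boundary circle from $\Lambda$.

Keep the pieces that contain tripods, and cap their boundary circles by discs. Contract each arc of $\Lambda$, and each cap bounded by a curve of $\Lambda$, to a point. This produces $N\le3m+b+2k$ points.

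A family of $t$ tripods becomes a simple bipartite graph with $t+N$ vertices and $3t$ edges. It is embedded in surfaces of total Euler genus at most $g$. Euler's formula gives $3t\le2(t+N)+2g$. Hence $t\le2N+2g=O(k+g)$. ∎

### 4.5. Proof of Proposition 4.1

By Lemmas 4.2 and 4.4, it suffices to find a cheapest rounding that satisfies (a).

A contact with at least three types is the center of a tripod, drawn along three edges of $\mathcal K$. These tripods are disjoint, so there are $O(k+g)$ such contacts. At each of them, we guess the one type that may be rounded away. There are $(2k)^{O(k+g)}$ guesses, and each guess prescribes some of the variables $u_F$.

For a contact $v$ with exactly two types, name the types $\kappa=+1$ and $\kappa=-1$, and introduce a variable $u_v=\pm1$. Condition (a) holds at $v$ if and only if $u_v$ can be chosen so that

$$
\tfrac12(\kappa u_v-\sigma u_F)\ge0\qquad\text{at every undecided corner of }v.
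\tag{4.3}
$$

Let $\Gamma$ be the subgraph of $\mathcal K$ that consists of:

- all nodes with midpoint labels, and all edges $ij$ between them, each carrying the form $\frac12(u_i-u_j)$;
- all two-type contacts, and their edges to undecided faces, each carrying the form in (4.3).

Vertices with midpoint labels receive dummy variables. Edges of the first kind receive the weight from (b), or weight zero if (b) does not involve them. By (a) and (b), each guess leaves a program of the kind treated in Lemma A.1. In the terminology of that lemma, edges of the first kind are positive, and an edge (4.3) has sign $\kappa\sigma$.

It remains to show that $\Gamma$ has $O(k+g)$ negative boundary walks. A ribbon neighborhood of $\Gamma$ is obtained as follows. Take the midpoint side of $\Lambda$, add thin neighborhoods of the two-type contacts and their edges, and puncture each triangle with three midpoint nodes.

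The walks around the punctures are positive. At most $2k$ boundary circles meet $\partial\Sigma$. Every other boundary circle consists of segments of $\Lambda$, separated by passages around a contact from one of its edges to the next.

Each passage contributes the sign $\kappa\sigma\kappa'\sigma'$. The type is constant along a segment of $\Lambda$, so the factors $\sigma$ cancel in pairs. Moreover, $\kappa\kappa'=-1$ exactly when the type changes. A negative circle therefore has an odd number of changes of type, and so it involves at least three types.

We can thus draw a tripod in a thin collar just outside each such circle. These tripods are disjoint, and Lemma 4.6 bounds their number. Lemma A.1 now solves each program in time $n^{O(k+g)}(\log W)^{O(1)}$. This proves Proposition 4.1, and with it Theorem 1.1. ∎

## Appendix A. Signed programs on surfaces

Let $\Gamma$ be a multigraph with at most $N\ge2$ vertices and edges, drawn without crossings on a surface of Euler genus $g$. Each edge $e=ij$ carries a form $\beta_e(u)=\frac12(\pm u_i\pm u_j)$. The edge is *positive* if the two signs differ, and *negative* otherwise. The sign of a walk is the product of the signs of its edges. The *boundary walks* of $\Gamma$ are the closed walks traced by the boundary of a ribbon neighborhood.

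Given rationals $c_i$ and $w_e\ge0$, consider the program

$$
\text{minimize}\quad\Phi(u)=\sum_ic_iu_i+\sum_ew_e|\beta_e(u)|\quad\text{over }u_i\in\{\pm1\},
$$

subject to $\beta_e(u)\ge0$ on a set of edges $E_0$, and with some $u_i$ prescribed.

The proof below adapts the passage to edge slacks that Conforti, Fiorini, Huynh, Joret and Weltge [CFHJW20] used for stable sets.

**Lemma A.1.** *If at most $r$ boundary walks are negative, the program can be solved, or found infeasible, in time $N^{O(1+r+g)}$ times a polynomial in the bit length of the data.*

*Proof.* *Step 1: reduction to a relaxed optimum at zero.* Solve the linear relaxation with $u_i\in[-1,1]$. If it is infeasible, so is the program. Otherwise, threshold rounding as in Lemma 4.3 gives an optimum $u^*$ with entries in $\{0,\pm1\}$.

Let $u$ be feasible for the program. Let $u'$ agree with $u^*$ where $u^*\ne0$, and with $u$ elsewhere. Then $u'$ is feasible. For small $\epsilon$, the point $u^*+\epsilon(u-u')$ is feasible for the relaxation, and

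$$
\Phi\big(u^*+\epsilon(u-u')\big)-\Phi(u^*)\le\epsilon\big(\Phi(u)-\Phi(u')\big).
$$

These claims are checked edge by edge. If $u^*$ vanishes at both ends, then $u'=u$ there. If it vanishes at neither end, then $u'=u^*$ there, and convexity applies. If it vanishes at exactly one end, then $\beta_e(u^*)=\pm\frac12$, and $\beta_e(u')$ is zero or has the same sign.

Hence $\Phi(u')\le\Phi(u)$, and we may fix the nonzero coordinates of $u^*$. On edges at a fixed vertex, the constraints now hold automatically and the costs become affine. Absorb these costs into the $c_i$, and drop constants. Keep the fixed vertices as dummy variables with no costs or constraints, so that $\Gamma$ is unchanged.

Now $u=0$ is an optimum of the relaxation. Put $f_e(s)=w_e|s|$, except that $f_e(s)=\infty$ for $s<0$ when $e\in E_0$. Linear programming duality provides subgradients $\mu_e$ of $f_e$ at $0$ such that $\sum_ic_iu_i+\sum_e\mu_e\beta_e(u)$ vanishes identically. The problem is therefore to minimize

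$$
\sum_e\varphi_e(\beta_e(u)),\qquad\varphi_e(s):=f_e(s)-\mu_es .
$$

Each $\varphi_e$ is non-negative, convex and positively homogeneous.

We may allow the $u_i$ to be arbitrary odd integers. Indeed, replacing each $u_i$ by its sign replaces the integer $\beta_e(u)$ by $0$ or by its sign, and this does not increase $\varphi_e$.

*Step 2: the slack vectors.* We treat each component of $\Gamma$ separately. Fix a root $0$ and a spanning tree.

For a walk $C$ from $i$ to $j$ with sign $\sigma$, telescoping gives $\frac12(u_i-\sigma u_j)=h_C(\beta(u))$. Here $h_C(s)$ is a sum with one term $\pm s_e$ for each step of $C$. For a closed walk at $i$, the value $h_C(\beta(u))$ is therefore $0$ if $C$ is positive, and $u_i$ if $C$ is negative.

Let $\mathcal C$ be the set of positive boundary walks. All boundary walks together span a subspace of codimension at most $g$ in the cycle space over $\mathbb F_2$. So $\mathcal C$ spans the cycle space together with $r'\le r+g$ fundamental cycles. We write these as closed walks $C_1,\dots,C_{r'}$ from the root, each using any edge at most twice.

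Fix $u_0\in\{\pm1\}$. We claim that an integer vector $s$ equals $\beta(u)$ for an odd vector $u$ with root value $u_0$ if and only if

$$
h_C(s)=0\quad(C\in\mathcal C),\qquad
h_{C_j}(s)=\begin{cases}0,&C_j\text{ positive},\\u_0,&C_j\text{ negative}.\end{cases}
\tag{A.1}
$$

Necessity was shown above. For sufficiency, solve $\beta_e(u)=s_e$ along the tree, which gives odd integers $u_i$. The vector $s-\beta(u)$ vanishes on the tree and is annihilated by all the forms in (A.1). On the non-tree edges, these forms have full column rank modulo $2$, hence over $\mathbb Q$. So $s=\beta(u)$.

*Step 3: a shortest path computation.* Define the *state* of $s$ as $\big((h_C(s))_{C\in\mathcal C},(h_{C_j}(s))_j\big)$. Form a directed graph on the integer states whose first part has $\ell^1$-norm at most $2$, and whose other entries lie in $[-2N,2N]$. There are $N^{O(1+r+g)}$ such states. Adding a signed unit vector $\pm\mathbf 1_e$ gives an arc of length $\varphi_e(\pm1)\ge0$, and we omit arcs of infinite length.

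A path from the zero state to the state prescribed by (A.1) yields a vector $s$ that satisfies (A.1). By subadditivity, $\sum_e\varphi_e(s_e)$ is at most the length of the path.

Conversely, let $u\in\{\pm1\}^{V(\Gamma)}$ be optimal. Then $\beta(u)$ is a sum of at most $N$ signed unit vectors on distinct edges. Each edge is traversed at most twice by the walks of $\mathcal C$, so each unit vector changes the first part of the state by at most $2$ in norm.

Order these unit vectors greedily. If the current first part is zero, take any remaining one. If it is nonzero at some $C$, take one that contributes the opposite sign at $C$. Such a vector exists because the total is zero, and adding it does not increase the norm. The partial sums thus form a path in the state graph, whose length is the optimal cost.

A shortest path computation for each of the two values of $u_0$ therefore solves the program. ∎

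## Appendix B. Two applications

### B.1. Shortest subdivisions

**Corollary B.1.** *Fix a graph $H$ and a genus $g$. A shortest subdivision of $H$ in $G$, optionally with prescribed branch vertices, can be found in polynomial time. In particular, this holds for a shortest cycle through a fixed number of given vertices in a given order.*

*Proof.* Guess the branch vertices, and the first and last edge of each subdivided edge. This determines all subdivided edges with at most one interior vertex. Delete their vertices and the branch vertices. For each consistent guess, the remaining paths form a linkage with distinct terminals. Apply Theorem 1.1 to each component of the remaining graph. ∎

### B.2. Spanning forests and loop-erased random walk

**Corollary B.2.** *The following quantities can be computed exactly in time $n^{O(k+g)}$:*

1. *the number of spanning forests with $k$ trees, each containing exactly one terminal pair of $\alpha$;*
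2. *the probability that the path between two given vertices in the uniform spanning tree visits $k$ given vertices in a given order.*

*Proof.* Take $x_e=1$ and $d_u=\deg u$. By the matrix-tree theorem, $\det\Delta_{V\setminus V(P)}$ counts the ways to extend $P$ to a spanning forest with one tree for each path. So the first quantity is $Z_\alpha$.

For the second, the number of spanning trees containing a given path $Q$ is $\det\Delta_{V\setminus V(Q)}$. Sum over the edges that $Q$ uses at its ends and at the prescribed vertices. As in Corollary B.1, this fixes $O(k)$ vertices of $Q$ and leaves a linkage. Remove the fixed vertices by setting $d_u=1$ there and $x_e=0$ on their edges. Each term is then a pure partition function, and Theorem 1.3 computes it. Finally, divide by the number of spanning trees. ∎

By Wilson's algorithm [Wil96], the second quantity is the ordered $k$-point function of loop-erased random walk.
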